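\documentclass[a4paper,11pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\area}{\mathrm{area}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\HF}{\widehat{HF}}

\newtheorem{Thm}{\textbf{Theorem}}[section]
\newtheorem{Lemma}[Thm]{\textbf{Lemma}}
\newtheorem{Cor}[Thm]{\textbf{Corollary}}
\newtheorem{Prop}[Thm]{\textbf{Proposition}}
\theoremstyle{remark}
\numberwithin{equation}{section}
\newtheorem{Def}[Thm]{\textbf{Definition}}
\newtheorem{Obs}[Thm]{\textbf{Observation}}
\newtheorem{Cnj}[Thm]{\textbf{Conjecture}}

\title[Floer homology in finite covers]{Exponential growth of Floer homology in finite covers of three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Heegaard Floer homology and embedded contact homology categorify the torsion invariants of three-manifolds, and torsion is conjectured to grow exponentially in the covers of a hyperbolic manifold.

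We prove that the categorified invariants do grow exponentially. Every closed hyperbolic three-manifold has a finite cover all of whose finite covers have Floer homology of dimension exponential in the degree. Among closed aspherical three-manifolds, this property characterizes those of positive simplicial volume. The lower bound also holds for the link Floer and embedded contact knot homologies of branched covers of hyperbolic links.
\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}

A closed oriented three-manifold $Y$ carries three Floer theories: Heegaard Floer homology \cite{OS1}, monopole Floer homology \cite{KM} and embedded contact homology. They are isomorphic by \cite{Ta,KLT,CGH1}, and in particular $\widehat{ECH}(Y)\cong\HF(-Y)$. We take all of them with coefficients in $\Z/2$.

These groups categorify torsion invariants. The graded Euler characteristic of the link Floer homology of a link in $S^3$ is, up to normalization, its Alexander polynomial \cite{OS3}. Spano \cite{Sp} extracted the same polynomial from embedded contact knot homology, using the zeta function of the Reeb flow, and the hat versions of the two link invariants have since been identified \cite{CGH2}. For a closed manifold, every torsion spin$^c$ structure contributes to $\HF$, so that
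\begin{equation}\label{eq:tors}
 \dim\HF(Y)\ \geq\ |\mathrm{Tors}\,H_1(Y;\Z)|.
\end{equation}

Torsion is expected to see hyperbolic geometry once one passes to finite covers. A tower of covers is \emph{cofinal} if the corresponding subgroups have trivial intersection. The following is the optimistic form of a conjecture studied by L\"uck, Bergeron and Venkatesh, and L\^e \cite{Lu,BV,Le}.

\begin{Cnj}\label{cnj}
If $(M_n)$ is a cofinal tower of finite regular covers of a closed hyperbolic three-manifold $M$, then
$$\lim_{n\to\infty}\frac{\log|\mathrm{Tors}\,H_1(M_n;\Z)|}{[M_n:M]}=\frac{\vol(M)}{6\pi}.$$
\end{Cnj}

By \eqref{eq:tors}, this predicts that Floer homology grows exponentially with the degree. Such growth is known in special families. In abelian covers it follows from the Mahler measure of the Alexander polynomial, when that measure exceeds one \cite{SW}. In cyclic branched covers of hyperbolic fibered knots it follows from the relation between knot Floer homology and fixed points of the monodromy \cite{Ni2,GS}; see \cite{BHS}. The closest result is due to Liu \cite{Liu}, who built exhausting towers of \emph{irregular} covers with exponential torsion growth. For cofinal towers of regular covers, L\^e \cite{Le} proved the upper bound in Conjecture \ref{cnj}, but we know of no earlier exponential lower bound, either for torsion or for Floer homology.

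\vspace{0.3cm}

In this paper we prove such a bound for Floer homology, and we prove it for all sufficiently deep covers at once. We call a compact irreducible three-manifold with empty or toroidal boundary a \emph{graph manifold} if its geometric decomposition has no hyperbolic piece, that is, if its simplicial volume vanishes. Covers are connected unless we say otherwise.

\begin{Thm}\label{thm:closed}
Let $M$ be a closed, oriented, irreducible three-manifold with infinite fundamental group.
\begin{enumerate}
\item If $M$ is not a graph manifold, there are a finite cover $M_0$ of $M$ and constants $c,C>0$ such that \emph{every} finite cover $M'$ of $M_0$ satisfies
$$\exp\big(c\,[M':M]\big)\ \leq\ \dim\HF(M')\ \leq\ \exp\big(C\,[M':M]\big).$$
The lower bound also holds for the reduced group $HF_{red}(M')$.
\item If $M$ is a graph manifold, then for each $\varepsilon>0$ there is a finite cover $M_0$ of $M$ such that every finite cover $M'$ of $M_0$ satisfies
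$$\dim\HF(M')\ \leq\ \exp\big(\varepsilon\,[M':M]\big).$$
\end{enumerate}
\end{Thm}

Thus \emph{the dimensions of the Floer homologies of the finite covers detect whether the simplicial volume is positive}. Since three-manifold groups are residually finite, we obtain:

\begin{Cor}
Every closed oriented hyperbolic three-manifold $M$ has a cofinal tower of finite regular covers $(M_n)$ with
$$\liminf_{n\to\infty}\frac{\log\dim\HF(M_n)}{[M_n:M]}=\liminf_{n\to\infty}\frac{\log\dim\widehat{ECH}(M_n)}{[M_n:M]}>0.$$
\end{Cor}

The lower bound has a version for manifolds with boundary, in terms of sutured Floer homology \cite{Ju1}.

\begin{Thm}\label{thm:sutured}
Let $M$ be a compact, oriented, irreducible three-manifold with nonempty toroidal boundary, which is not a graph manifold. There are a finite cover $M_0$ of $M$ and a constant $c>0$ with the following property. If $M'$ is a finite cover of $M_0$ and $\gamma$ consists of two parallel, oppositely oriented, essential curves on each component of $\partial M'$, then
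$$\dim SFH(M',\gamma)\ \geq\ \exp\big(c\,[M':M]\big).$$
\end{Thm}

Let $M$ be the exterior of a link $L\subset S^3$. A finite cover $M'$ extends to a branched cover $(Y',L')$ of $(S^3,L)$. For meridional sutures, $SFH(M',\gamma)$ is the link Floer homology $\widehat{HFL}(L',Y')$. By \cite{CGH2} it has the same dimension as the sutured embedded contact homology of $(M',\gamma)$, which is how $\widehat{ECK}(L',Y')$ is defined in \cite{CGHH}.

\begin{Cor}
Let $L\subset S^3$ be a hyperbolic link. There is $c>0$ such that, for all branched covers $(Y',L')$ factoring through a certain fixed one,
$$\dim\widehat{ECK}(L',Y')=\dim\widehat{HFL}(L',Y')\ \geq\ \exp\big(c\,[Y':S^3]\big).$$
\end{Cor}

We do not obtain the constant $\vol(M)/6\pi$, nor any universal multiple of the volume. We also prove no lower bound for covers that do not factor through $M_0$, and none for torsion itself.

\vspace{0.3cm}

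The proof uses a property of Floer homology which is invisible in the Alexander polynomial of $M'$. The part of Floer homology that is extremal with respect to a surface $S'\subset M'$ depends only on the manifold obtained by cutting along $S'$. It can therefore be computed in the double $D$ of that manifold, where it splits according to the spin$^c$ structures of $D$. Although $b_1(M')$ is sublinear in the degree along a cofinal regular tower, $b_1(D)$ is linear. We choose $S'$ so that the corresponding face of the dual Thurston ball of $D$ contains a large section of a cube. A volume estimate then shows that this face has exponentially many vertices, and each vertex carries Floer homology.

Several of the ingredients have a history. Juh\'asz \cite{Ju2} bounded the rank of sutured Floer homology from below by the dimension of a polytope. Doubling along a surface is used in \cite{AST}, and the Thurston norm is compared with area in \cite{Th,BSV,BD}. The vertex count rests on Maurey's empirical method \cite{Pi}.

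\section{Review of Floer homology and the Thurston norm}

\subsection{Preliminaries}

All three-manifolds and surfaces are oriented.

\subsubsection{The Thurston norm}

Let $X$ be a compact three-manifold with empty or toroidal boundary, and let $x_X$ be the Thurston seminorm on $H_2(X,\partial X;\R)$. The \emph{dual ball}
$$B(X)=\{u\in H^2(X,\partial X;\R)\ :\ |\langle u,a\rangle|\leq x_X(a)\ \text{ for all }a\}$$
is a compact convex polytope \cite{Th}. If $X$ is irreducible and is cut by incompressible tori into pieces $X_j$, then
\begin{equation}\label{eq:add}
 x_X(a)\ \geq\ \sum_j x_{X_j}(a\cap X_j);
\end{equation}
see \cite{EN}. Hence, if $u_j\in B(X_j)$, the sum of the extensions by zero of the $u_j$ lies in $B(X)$.

Put $X^\circ=X\cup(\partial X\times[0,\infty))$. A \emph{cusped metric} is a complete metric on $X^\circ$ of sectional curvature at most $-1$, in which each end is a quotient of a horoball of constant curvature. A \emph{relative cycle} in $X^\circ$ is a real Lipschitz $2$-chain whose boundary lies in the ends. It defines a class in $H_2(X,\partial X;\R)$. The following is standard.

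\begin{Lemma}\label{lem:area}
Let $X$ have a cusped metric and let $u\in H^2(X,\partial X;\R)$. If $2\pi|\langle u,\sigma\rangle|\leq\area(\sigma)$ for all relative cycles $\sigma$, then $u\in B(X)$.
\end{Lemma}

\begin{proof}
The relative simplicial volume of a connected surface $F$ is $2\max(0,-\chi(F))$. So a class $a$ is represented by singular relative cycles of $\ell^1$-norm arbitrarily close to $2x_X(a)$, or smaller. Straighten the simplices. This does not change the relative class, because horoballs are convex. A straight triangle is ruled and has geodesic sides, so its area is at most $\pi$. Therefore $2\pi|\langle u,a\rangle|\leq 2\pi x_X(a)$.
\end{proof}

\subsubsection{Subgroups of three-manifold groups}

Let $P$ be a compact three-manifold whose interior has a complete hyperbolic metric of finite volume; $P$ may be closed. We use the following results, for which \cite{AFW} is a general reference.

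\begin{itemize}
\item[(G1)] The group $\pi_1P$ contains a quasi-Fuchsian subgroup $H$, without parabolic elements, isomorphic to the group of a closed surface $\Sigma$ \cite{KaM,MZ,BC}.
\item[(G2)] Such an $H$ is separable, and is a retract of a finite index subgroup of $\pi_1P$ \cite{Ag,Wi,HW,CDW}. By separability, each compact subset of $\mathbb H^3/H$ embeds in an intermediate cover which is finite over the interior of $P$ \cite{Sc}.
\item[(G3)] The group of each finite cover of $P$ is conjugacy separable: two non-conjugate elements remain non-conjugate in some finite quotient \cite{HWZ}.
\item[(G4)] If $P$ is a piece of the geometric decomposition of $M$ and $P_0\to P$ is a finite cover, there is a finite regular cover of $M$ in which every component of the preimage of $P$ covers $P_0$ \cite{WZ}. (When $\partial M\neq\emptyset$, apply the closed case to the double of $M$.)
\end{itemize}

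The next lemma is a well known consequence of conjugacy separability.

\begin{Lemma}\label{lem:conj}
Let $\Gamma$ be a conjugacy separable group and $\rho\colon\Gamma\to H$ a retraction onto a subgroup. Suppose that none of $\gamma_1,\dots,\gamma_n\in\Gamma$ is conjugate into $H$. Then $H$ lies in a finite index subgroup of $\Gamma$ into which no $\gamma_i$ is conjugate.
\end{Lemma}

\begin{proof}
Since $\gamma_i$ is not conjugate to $\rho(\gamma_i)$, there is a finite index normal subgroup $K_0$ such that they are not conjugate modulo $K_0$, for every $i$. The subgroup $K=K_0\cap\rho^{-1}(K_0)$ is normal, of finite index, and satisfies $\rho(K)\subset K$. If $\gamma_i$ were conjugate to $hk$ with $h\in H$ and $k\in K$, then both $\gamma_i$ and $\rho(\gamma_i)$ would be conjugate to $h$ modulo $K$. So $HK$ is the required subgroup.
\end{proof}

\subsubsection{Cycles of least area}\label{sss:gmt}

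Let $X$ be a compact Riemannian three-manifold whose metric is a product near the boundary. Each class in $H_2(X,\partial X;\Z)$ contains an integral relative cycle $\Theta$ of least area. Its double is area minimizing in the double of $X$, so $\Theta$ is a smooth embedded minimal surface with multiplicities \cite{Si}. As the codimension is one, $\Theta$ also has least area among \emph{real} relative cycles in its class \cite[\S5]{Fe}.

By the monotonicity formula, each component of $\Theta$ is covered by a bounded number of small balls. It therefore lies in a connected open set $W$ such that
\begin{itemize}
\item any two points of $W$ are joined in $W$ by a path of length at most $L_0$;
\item $\pi_1W$ is generated by loops of length at most $L_0$.
\end{itemize}
The constant $L_0$ depends only on an upper bound for $\area(\Theta)$, and on bounds for the curvature and the injectivity radius of the double of $X$.

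\subsubsection{Polytopes with few vertices}

\begin{Lemma}\label{lem:convex}
Let $\mathcal H\subset\R^n$ be a subspace of dimension $b\geq1$, and let $V\subset\mathcal H$ be a finite set of vectors of Euclidean length at most $K\sqrt b$. Suppose that the convex hull of $V$ contains a translate of $\mathcal H\cap[-\varepsilon,\varepsilon]^n$. Then $|V|\geq 2^{b/k}$ for any integer $k\geq 2\pi eK^2/\varepsilon^2$.
\end{Lemma}

\begin{proof}
A point $y$ of the convex hull is the expectation of a random element of $V$. The average of $k$ independent samples has mean square distance at most $K^2b/k$ from $y$. Hence the convex hull is covered by at most $|V|^k$ balls of radius $K\sqrt{b/k}$. A ball of radius $r$ in $\mathcal H$ has volume at most $(2\pi er^2/b)^{b/2}$, so each of these balls has volume at most $\varepsilon^b$. By Vaaler's theorem \cite{Va}, the section $\mathcal H\cap[-\varepsilon,\varepsilon]^n$ has volume at least $(2\varepsilon)^b$. Thus $|V|^k\geq2^b$.
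\end{proof}

\subsection{Floer homology relative to a surface}

Let $Y$ be a closed connected three-manifold and $\s$ a non-torsion spin$^c$ structure. The monopole Floer homology $HM(Y,\s)$ is finite dimensional. It is isomorphic to $HF^+(Y,\s)=HF_{red}(Y,\s)$, compatibly with the $U$-maps \cite{KLT}.

Let $F\subset Y$ be a nonempty closed embedded surface whose components $F_i$ have genus at least two. Following \cite{KM2}, let $HM(Y|F)$ be the sum of the groups $HM(Y,\s)$ over those $\s$ with
$$\langle c_1(\s),F_i\rangle=|\chi(F_i)|\quad\text{for all }i.$$
If $Y$ is disconnected and $F$ meets every component, take the tensor product over the components. By duality, $HM(Y|F)$ and $HM(-Y|F)$ have the same dimension. We need two further facts.

\begin{itemize}
\item[(F1)] \emph{Detection of the Thurston norm} (\cite[\S41]{KM}; see also \cite{OS2,Ni1}). If $Y$ is connected and irreducible, each nonzero vertex of $B(Y)$ is the real class $c_1(\s)$ for some $\s$ with $HM(Y,\s)\neq0$.
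\item[(F2)] \emph{Excision} \cite[\S3]{KM2}. Let $F_1,F_2$ be components of $F$ of the same genus. Suppose that they lie in different components of $Y$ and are non-separating, or that they lie in the same component and their union is non-separating. Cut $Y$ along both, and glue the positive side of each to the negative side of the other, obtaining $(\widetilde Y,\widetilde F)$. Then $HM(Y|F)\cong HM(\widetilde Y|\widetilde F)$.
\end{itemize}

The isomorphism in (F2) is induced by a cobordism which is a product away from $F_1\cup F_2$. This is why the other components of $F$ can be carried along.

Apply (F2) to a non-separating component $F_1\subset Y$ and to the fiber of $F_1\times S^1$. The cobordism is connected, so the $U$-map of $HM(Y|F)$ can be computed on the one-dimensional group $HM(F_1\times S^1|F_1)$, where it vanishes. The exact triangle relating $\HF$ to the $U$-map on $HF^+$ then gives
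\begin{equation}\label{eq:hat}
 \dim\HF(Y)\ \geq\ \dim HM(Y|F)
\end{equation}
whenever $F$ has a non-separating component.

\begin{Lemma}\label{lem:double}
Let $S\neq\emptyset$ and $R$ be disjoint closed surfaces in a closed connected three-manifold $Y$, with all components of genus at least two. Suppose that some $u\in H^2(Y;\R)$ satisfies $\langle u,S_i\rangle=|\chi(S_i)|$ for every component $S_i$ of $S$. Let $D$ be the double of the manifold obtained by cutting $Y$ along $S$. Let $F\subset D$ consist of the two copies of $S$ and the two copies of $R$, oriented like $S$ and $R$. Then
$$\dim HM(D|F)=\big(\dim HM(Y|S\cup R)\big)^2.$$
\end{Lemma}

\begin{proof}
Start from $Y\sqcup-Y$, with a copy of $S\cup R$ in each summand. Performing the exchange of (F2) on the two copies of $S_i$, for each $i$ in turn, produces $(D,F)$. We must check that each exchange preserves the Floer group.

At each stage, consider the directed graph dual to the components of the two copies of $S$. Weight each edge by the absolute value of the Euler characteristic of its surface. The class $u$ vanishes on the boundary of each complementary piece, so at each vertex the incoming and outgoing weights are equal. Hence no edge disconnects its component.

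It follows that (F2) applies, unless the two edges lie in one component and disconnect it together. In that case they cross the cut in opposite directions. The exchange then produces two components, and it is the inverse of an exchange to which (F2) applies.
\end{proof}

\subsection{Sutured manifolds}\label{ss:closure}

Let $(M',\gamma)$ be as in Theorem \ref{thm:sutured}. We recall its closure from \cite{KM2}. Let $G$ be a connected surface of genus at least two, with one boundary circle for each suture. Attach $G\times[-1,1]$ to $M'$ along annular neighborhoods of the sutures. The result has two boundary components. Glue them by a diffeomorphism which is the identity on $G$ and matches the two remaining annuli in each torus of $\partial M'$.

We obtain a closed manifold $Y$ containing a connected surface $R$, the image of the boundary. By \cite{Lek} and \cite{KLT},
\begin{equation}\label{eq:closure}
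 SFH(M',\gamma)\cong HM(Y|R).
\end{equation}

The manifold $Y$ is a union, along incompressible tori, of three kinds of pieces: a slightly smaller copy of $M'$, the product $G\times S^1$, and one copy of (pair of pants)$\times S^1$ for each torus of $\partial M'$. In particular $Y$ is irreducible. The surface $R$ is disjoint from the smaller copy of $M'$, it meets $G\times S^1$ in a fiber, and $\chi(R)=\chi(G)$.

\section{Calibrated surfaces}\label{sec:cal}

In this section we construct the surfaces along which we will cut. They are totally geodesic and area minimizing for a negatively curved metric. Moreover, they remain minimizing when the area away from them is discounted by a fixed factor.

\begin{Def}\label{def:cal}
Let $X$ be a compact three-manifold with empty or toroidal boundary. A nonempty closed surface $S$ in its interior is \emph{calibrated} if there are a cusped metric $g$, a smooth function $\varphi\colon X^\circ\to(0,1]$ and a class $u\in H^2(X,\partial X;\R)$ such that:
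\begin{enumerate}
\item $S$ has a collar $S\times[-1,1]$ in $X$ on which $g=dr^2+\cosh^2(r)\,h$, where $h$ is a hyperbolic metric on $S$;
\item $\varphi=4/5$ outside $S\times(-\frac12,\frac12)$;
\item $\langle u,S_i\rangle=|\chi(S_i)|$ for each component $S_i$ of $S$;
\item $2\pi|\langle u,\sigma\rangle|\leq\int_\sigma\varphi\,dA_g$ for every relative cycle $\sigma$.
\end{enumerate}
\end{Def}

\begin{Obs}\label{obs:lift}
A calibrated surface is totally geodesic, hence incompressible. Its preimage in any finite cover is calibrated by the pull-backs of $g$, $\varphi$ and $u$.
\end{Obs}

\begin{Prop}\label{prop:cal}
Let $P$ be a compact three-manifold whose interior is hyperbolic of finite volume. Then $P$ has a finite cover $P_0$ containing a calibrated surface $S$, such that $\partial P_0$ has at most $|\chi(S)|/2$ components.
\end{Prop}

The proof occupies the rest of the section. Rescale the hyperbolic metric to a metric $g_0$ of curvature $-4$. Fix $H\cong\pi_1\Sigma$ as in (G1), and let $(M_H,g_0)$ be the corresponding cover of the interior of $P$.

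\subsection{A model metric}

We first make $\Sigma$ totally geodesic, by a slow interpolation of the kind used in \cite{FJ}. Fix a hyperbolic metric $h$ on $\Sigma$ and put $A=2\pi|\chi(\Sigma)|$.

\begin{Lemma}\label{lem:metric}
There are a diffeomorphism $M_H\cong\Sigma\times\R$ and a metric $g=dr^2+g_r$ of curvature at most $-1$ such that $g=g_0$ outside a compact set, $g_r=\cosh^2(r)\,h$ for $|r|\leq1$, and $g_r$ increases with $|r|$.
\end{Lemma}

\begin{proof}
Choose a compact neighborhood of the convex core with smooth, strictly convex boundary. It is diffeomorphic to $\Sigma\times[0,1]$. On each of the two ends, $g_0=dr^2+g^0_r$, where $r\geq0$ is the distance from this neighborhood. The tensor $e^{-4r}g_r^0$ is a polynomial in $e^{-4r}$ whose constant term is a Riemannian metric.

Let $q\colon[0,\infty)\to[1,4]$ be smooth, equal to $1$ on $[0,1]$ and to $4$ on $[2,\infty)$. Solve $f''=qf$ with $f(0)=1$ and $f'(0)=0$. Then $f''\geq f$ and $1+(f')^2\geq f^2$, so $dr^2+f^2h$ has curvature at most $-1$. For $r\geq2$, the tensor $e^{-4r}f^2h$ is again a polynomial in $e^{-4r}$ with positive definite constant term.

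Take a smooth function $\beta\colon[0,\infty)\to[0,1]$, equal to $0$ on $[0,1]$ and to $1$ on $[2,\infty)$. For large $\ell$, set
$$g_r=(1-\beta(r/\ell))\,f^2h+\beta(r/\ell)\,g_r^0 .$$
For $r\in[\ell,2\ell]$ we have $g_r=e^{4r}k_r$, where $k_r$ stays in a compact set of metrics and its $r$-derivatives are $O(1/\ell)$ in $C^\infty$. The level surfaces thus have shape operator $2\,\mathrm{id}+O(1/\ell)$, with derivatives $O(1/\ell)$, and intrinsic curvature $O(e^{-4\ell})$. By the Gauss, Codazzi and Riccati equations, all sectional curvatures there are $-4+O(1/\ell)$. Fix $\ell$ large, and glue the two resulting halves along $r=0$.
\end{proof}

Pull back the area form of $h$ to $\Sigma\times\R$. We obtain a closed $2$-form $\omega_0$ with
\begin{equation}\label{eq:radial}
 |\omega_0|_g\ \leq\ \cosh^{-2}(\min(|r|,1)).
\end{equation}
Since $\cosh^{-2}(\frac12)<\frac45$, we can fix a smooth function $\varphi_0(r)$ with values in $[\frac45,1]$, equal to $\frac45$ for $|r|\geq\frac12$, such that $|\omega_0|_g\leq\varphi_0$. Note that $\varphi_0(0)=1$.

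\subsection{Removing short loops}

We view $P$ as the complement of a system of open horospherical cusps in its interior. We are free to choose these cusps as deep as we like.

\begin{Lemma}\label{lem:covers}
Let $L\geq1$. There are a choice of cusps, finite covers $P_2\to P_1\to P$ with $H\subset\pi_1P_2$, and a collar $\mathcal C=\Sigma\times[-w,w]\subset M_H$, with the following properties.
\begin{enumerate}
\item[(a)] The $1$-neighborhood of $\partial P$ is a union of horospherical collars. The collar $\mathcal C$ contains the region where $g\neq g_0$, and it embeds in $P_1$ at distance greater than $1$ from $\partial P_1$.
\item[(b)] The class $[\Sigma]\in H_2(P_1,\partial P_1;\R)$ is nonzero.
\item[(c)] Each essential loop in $P_2$ of $g_0$-length at most $L$ projects to a loop in $P_1$ which is freely homotopic into $H$. The $L$-neighborhood of the loop lies in the preimage of $\mathcal C$.
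\end{enumerate}
\end{Lemma}

\begin{proof}
As $H$ is convex cocompact, the essential loops in $M_H$ of length at most $L$ lie in a compact set. Take $w$ so large that $\mathcal C$ contains their $L$-neighborhoods, as well as the region where $g\neq g_0$. Choose the cusps deep enough to be far from the image of $\mathcal C$.

By (G2), there is a finite cover $P_1$ in which $\mathcal C$ embeds and whose group retracts onto $H$. This gives (a). The retraction defines a map $P_1\to\Sigma$, which has degree one on $\Sigma$ and degree zero on each torus. This gives (b).

The compact manifold $P_1$ has finitely many free homotopy classes of loops of length at most $L$. Apply (G3) and Lemma \ref{lem:conj} to those which are not conjugate into $H$, and let $P_2$ be the resulting cover. A loop as in (c) then projects to a loop which is conjugate into $H$. That loop lifts to a loop of the same length in $M_H$, and (c) follows from the choice of $w$.
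\end{proof}

\subsection{Construction of the calibration}

\begin{proof}[Proof of Proposition \ref{prop:cal}]
Apply Lemma \ref{lem:covers}, with a value of $L$ to be fixed below. Replacing $g_0$ by $g$ on $\mathcal C$ gives a cusped metric on $P_1^\circ$. We lift it to $P_2^\circ$ and still call it $g$.

Let $\Sigma_0,\dots,\Sigma_n$ be the components of the preimage of $\Sigma$ in $P_2$. Let $d_j$ be the degree of $\Sigma_j$ over $\Sigma$, and $\mathcal C_j$ the lift of $\mathcal C$ that contains $\Sigma_j$. Since $H\subset\pi_1P_2$, we may assume that $d_0=1$.

Let $S$ be the union of those $\Sigma_j$ with $d_j=1$ and $[\Sigma_j]=[\Sigma_0]$ in $H_2(P_2,\partial P_2;\R)$. Put $\varphi=\varphi_0(r)$ on the collars $\mathcal C_j$ with $\Sigma_j\subset S$, and $\varphi=4/5$ elsewhere. Conditions (1) and (2) of Definition \ref{def:cal} hold.

Area for the metric $\varphi g$ is the integral of $\varphi\,dA_g$. Near $\partial P_2$ this metric is $\frac45(ds^2+e^{4s}g_{\mathrm{flat}})$, where $s$ is the $g_0$-distance to the boundary. Replace $e^{4s}$ by a fixed smooth function $\psi$ with $1\leq\psi\leq e^{4s}$, which is equal to $1$ near $s=0$ and to $e^{4s}$ for $s\geq\frac12$. We obtain a metric $g'\leq\varphi g$ on $P_2$. It is a product near the boundary, and it equals $\varphi g$ on every $\mathcal C_j$.

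The local models for $g'$ do not depend on $L$. So its curvature, and its bi-Lipschitz constant with respect to $g_0$, are bounded independently of $L$. By Lemma \ref{lem:covers}(c), an essential loop in $P_2$ has $g_0$-length at least the minimum of $1$ and the systole of $M_H$. Hence the injectivity radius of the double of $(P_2,g')$ is also bounded below independently of $L$.

Consequently the constant $L_0$ of \S\ref{sss:gmt}, for cycles of area at most $A$ and converted to $g_0$-length, does not depend on $L$. \emph{We take $L=\max(1,L_0)$.}

\vspace{0.2cm}

\emph{Claim: the least $g'$-area in the class $[\Sigma_0]$ is $A$.}

The surface $\Sigma_0$ has area $A$. Suppose that a least area cycle $\Theta$ in its class has smaller area. Consider a component of $\Theta$, with the neighborhood $W$ given by \S\ref{sss:gmt}.

If $\pi_1W\to\pi_1P_2$ is trivial, the component lifts to the universal cover $\widetilde P$ of $P_2$. This is the complement in $\mathbb H^3$ of disjoint open horoballs, so $H_2(\widetilde P,\partial\widetilde P)=0$. The component is therefore null-homologous.

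Otherwise $W$ contains an essential loop of length at most $L$. By Lemma \ref{lem:covers}(c), $W$ lies in some $\mathcal C_j$. The component, with its multiplicity, is then homologous in $\mathcal C_j$ to $m\Sigma_j$ for some integer $m$. Integrating $\omega_0$ and using \eqref{eq:radial}, we see that its $g'$-area is at least $\frac45|m|d_jA$. If $\Sigma_j\subset S$, it is at least $|m|A$, because $|\omega_0|_g\leq\varphi_0$.

Since $\area(\Theta)<A$, the sum of the integers $|m|d_j$ over all components of this second kind is less than $5/4$. The sum is not zero, by Lemma \ref{lem:covers}(b). So exactly one component contributes, and it has $|m|=d_j=1$. Hence $[\Sigma_0]=m[\Sigma_j]$. Projecting to $P_1$ shows that $m=1$. Then $\Sigma_j\subset S$, and this component has area at least $A$. This contradiction proves the claim.

\vspace{0.2cm}

The infimum of the $g'$-areas of real relative cycles is a seminorm on $H_2(P_2,\partial P_2;\R)$. By the claim and \S\ref{sss:gmt}, its value on $[\Sigma_0]$ is $A$. The Hahn--Banach theorem gives a class $u$ with $2\pi\langle u,\Sigma_0\rangle=A$ such that $2\pi|\langle u,\cdot\rangle|$ is bounded by this seminorm.

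All components of $S$ are homologous to $\Sigma_0$ and diffeomorphic to it, which gives (3). To obtain (4), discard the part of a relative cycle that lies in the ends, and use $g'\leq\varphi g$. Thus $S$ is calibrated in $P_2$.

Finally, by residual finiteness, $P_2$ has finite regular covers in which every boundary torus has arbitrarily large degree. Let $P_0$ be one in which these degrees are at least the number of components of $\partial P_2$. Then $\partial P_0$ has at most $[P_0:P_2]$ components. The preimage of $S$ is calibrated, and its Euler characteristic has absolute value at least $2[P_0:P_2]$.
\end{proof}

\section{Dimensions of Floer homology}

\subsection{A face with many vertices}

Both lower bounds will follow from the next proposition.

\begin{Prop}\label{prop:main}
Let $P_0$ and $S$ be as in Proposition \ref{prop:cal}. There is $c_0>0$ with the following property. Let $P'\to P_0$ be a finite cover of degree $d$, possibly disconnected, and let $S'$ be the preimage of $S$. Suppose that $P'$ is embedded, with incompressible boundary, in a closed connected irreducible three-manifold $Y$. Put $Z=Y\setminus\mathrm{int}(P')$. Let $R\subset Z$ be empty, or a closed connected surface of genus at least two with $x_Z([R])=|\chi(R)|$. Then
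$$\dim HM(Y|S'\cup R)\ \geq\ \exp(c_0d).$$
\end{Prop}

\begin{proof}
Let $N_0$ and $N'$ be the results of cutting $P_0$ along $S$ and $P'$ along $S'$. The boundary of $N'$ consists of two copies $S'_\pm$ of $S'$ and a union $T$ of tori.

Let $E$ be the double of $N'$ along $S'_\pm$, and let $f\colon E^\circ\to P_0^\circ$ be the folding map followed by the projection. By condition (1) of Definition \ref{def:cal}, $f^*g$ is a smooth cusped metric on $E^\circ$.

Let $(D,F)$ be the pair associated with $(Y,S',R)$ in Lemma \ref{lem:double}. That lemma applies, using the pull-back of $u$ extended by zero. The manifold $D$ is the union of $E$ and two copies of $Z$ along incompressible tori. Its components are irreducible, since $S'$ is incompressible.

Every $v\in B(D)$ satisfies $\langle v,F_i\rangle\leq|\chi(F_i)|$ for each component $F_i$ of $F$. Hence
$$\mathcal F=\{v\in B(D)\ :\ \langle v,F_i\rangle=|\chi(F_i)|\ \text{ for all }i\}$$
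is a face of $B(D)$, or is empty. Let $V$ be its set of vertices. Apply (F1) to each component of $D$. Each element of $V$ is then the first Chern class of a spin$^c$ structure which contributes nontrivially to $HM(D|F)$. By Lemma \ref{lem:double},
\begin{equation}\label{eq:vertices}
 \big(\dim HM(Y|S'\cup R)\big)^2=\dim HM(D|F)\ \geq\ |V|.
\end{equation}

It remains to bound $|V|$ from below. Fix a simplicial triangulation of $N_0$, with $n_0$ oriented edges, and lift it to $N'$. Identify both the real $1$-chains and the real $1$-cochains of $N'$ with $\R^{n_0d}$. The constants $\varepsilon$ and $C_1$ below do not depend on $P'$, $Y$ or $R$.

\vspace{0.2cm}

\emph{Step 1: a section of a cube in $\mathcal F$.} Push the $1$-skeleton of $N_0$, by an isotopy, into the interior of the region of $N_0$ where $\varphi=4/5$. For each vertex $p$, choose a $3$-form $\mu_p$ of integral one supported near $p$. For each edge $l$ from $p$ to $q$, choose a $2$-form $\omega_l$ supported in a ball around $l$, inside the same region, with $d\omega_l=\mu_q-\mu_p$. These forms lift to $N'$.

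For a $1$-cycle $z$ of $N'$, the form $\omega_z=\sum_l z_l\,\omega_l$ is closed and, up to an overall sign, Poincar\'e dual to $z$. We regard it as a form on the first half of $E$. The supports of the $\omega_l$ have bounded overlap. So there is $\varepsilon>0$ such that $|\omega_z|_g\leq\frac1{10\pi}$ whenever $\|z\|_\infty\leq\varepsilon$.

For such $z$ and any relative cycle $\sigma$ in $E^\circ$, condition (4) gives
$$2\pi\,|\langle f^*u+[\omega_z],\sigma\rangle|\ \leq\ \int_\sigma\Big(\varphi\circ f+\tfrac15\,\mathbf 1_{\mathrm{supp}\,\omega_z}\Big)\,dA\ \leq\ \area(\sigma).$$
By Lemma \ref{lem:area}, $f^*u+[\omega_z]\in B(E)$.

By the hypothesis on $R$, there is $u_Z\in B(Z)$ with $\langle u_Z,R\rangle=|\chi(R)|$. (Take $u_Z=0$ if $R$ is empty.) Let $v_0\in H^2(D;\R)$ be the sum of the extensions by zero of $f^*u$ and of the two copies of $u_Z$. By \eqref{eq:add}, $v_0+[\omega_z]\in B(D)$. The form $\omega_z$ vanishes near $F$, so condition (3) gives
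\begin{equation}\label{eq:cube}
 v_0+[\omega_z]\in\mathcal F\qquad\text{for every cycle $z$ with }\|z\|_\infty\leq\varepsilon .
\end{equation}

\vspace{0.2cm}

\emph{Step 2: a large space of test classes.} Let $\mathcal H\subset\R^{n_0d}$ consist of the vectors which are both cycles and cocycles, and whose cohomology class vanishes on $T$. By discrete Hodge theory, $\mathcal H$ is isomorphic to the kernel of $H^1(N';\R)\to H^1(T;\R)$.

Let $\tau$ be the number of components of $T$, so that $\tau\leq|\chi(S')|/2$. Poincar\'e duality gives
$$b_1(N')\geq\tfrac12\,b_1(\partial N')=b_1(S')+\tau\geq|\chi(S')|+\tau.$$
Therefore
\begin{equation}\label{eq:dim}
 b:=\dim\mathcal H\ \geq\ b_1(N')-2\tau\ \geq\ \tfrac12|\chi(S')|\ \geq\ d .
\end{equation}

The Lefschetz dual of $\alpha\in\mathcal H$ has trivial boundary in $H_1(T;\R)$, so it lifts to $H_2(N',S'_\pm;\R)$. Choose such a lift linearly in $\alpha$, and double it to a class $a(\alpha)\in H_2(D;\R)$. Different lifts differ by classes of tori, on which $x_D$ vanishes. We claim that
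\begin{equation}\label{eq:norm}
 x_D(a(\alpha))\ \leq\ C_1\|\alpha\|_1 .
\end{equation}

By homogeneity and density, we may assume that $\alpha$ is integral. It then defines a map $N'\to S^1$ which is affine on simplices. A generic level set is a dual surface made of at most a constant times $\|\alpha\|_1$ normal discs. Its boundary in each torus of $T$ is null-homologous, so it can be capped off there by discs and annuli. Doubling along $S'_\pm$ gives a closed surface which represents $a(\alpha)$ up to tori, and whose complexity is at most a constant times the number of normal discs. This proves \eqref{eq:norm}.

\vspace{0.2cm}

\emph{Step 3: counting.} Define a linear map $\Pi\colon H^2(D;\R)\to\mathcal H$ by
$$\Pi(v)\cdot\alpha=\langle v,a(\alpha)\rangle\qquad\text{for all }\alpha\in\mathcal H .$$
For $v\in B(D)$, inequality \eqref{eq:norm} and the Cauchy--Schwarz inequality give $|\Pi(v)\cdot\alpha|\leq C_1\sqrt{n_0d}\,\|\alpha\|_2$. With \eqref{eq:dim}, this yields
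$$\|\Pi(v)\|_2\leq C_1\sqrt{n_0}\,\sqrt b .$$

For $z\in\mathcal H$ we have $\langle[\omega_z],a(\alpha)\rangle=\pm z\cdot\alpha$, with a fixed sign. Hence $\Pi([\omega_z])=\pm z$. By \eqref{eq:cube}, the set $\Pi(\mathcal F)$, which is the convex hull of $\Pi(V)$, contains a translate of $\mathcal H\cap[-\varepsilon,\varepsilon]^{n_0d}$.

Fix an integer $k\geq2\pi eC_1^2n_0/\varepsilon^2$. Lemma \ref{lem:convex} and \eqref{eq:dim} give $|V|\geq2^{b/k}\geq2^{d/k}$. By \eqref{eq:vertices}, the proposition holds with $c_0=(\log2)/2k$.
\end{proof}

\begin{Obs}
The vertices of $\mathcal F$ distinguish spin$^c$ structures on $D$. The corresponding Floer classes of $Y$ need not lie in different spin$^c$ structures. The argument therefore says nothing about the order of $H_1(Y;\Z)$.
\end{Obs}

\subsection{The lower bounds}

Let $M$ be as in Theorem \ref{thm:closed}(1) or Theorem \ref{thm:sutured}, and let $P$ be a hyperbolic piece of $M$. Choose $P_0$ by Proposition \ref{prop:cal}, and then $M_0$ by (G4). If $M'$ is a finite cover of $M_0$, the preimage $P'\subset M'$ of $P$ has incompressible boundary. It covers $P_0$ with total degree
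$$d=[M':M]/[P_0:P].$$
Put $c=c_0/[P_0:P]$.

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:closed}(1)]
Apply Proposition \ref{prop:main} with $Y=M'$ and $R=\emptyset$. We obtain
$$\dim HM(M'|S')\geq\exp\big(c\,[M':M]\big).$$
This group is supported in non-torsion spin$^c$ structures, so it is a summand of $HF_{red}(M')$. The components of $S'$ are non-separating, since the calibrating class is nonzero on each of them. Hence \eqref{eq:hat} gives the bound for $\HF(M')$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:sutured}]
Let $(Y,R)$ be the closure of $(M',\gamma)$ described in \S\ref{ss:closure}, and place $P'$ in the smaller copy of $M'$. The complement $Z$ of $P'$ contains $G\times S^1$ with incompressible boundary, and $R$ meets this piece in a fiber. By \eqref{eq:add},
$$x_Z([R])\geq|\chi(G)|=|\chi(R)|,$$
so equality holds and Proposition \ref{prop:main} applies. The group $HM(Y|S'\cup R)$ is a summand of $HM(Y|R)$, and the theorem follows from \eqref{eq:closure}.
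\end{proof}

\subsection{The upper bounds}

Let $t(Y)$ be the least number of tetrahedra in a triangulation of $Y$, where faces may be identified arbitrarily. The following estimate is elementary. The only delicate point is admissibility when $b_1(Y)>0$.

\begin{Prop}\label{prop:upper}
There is a universal constant $C_0$ such that $\dim\HF(Y)\leq\exp(C_0\,t(Y))$ for every closed connected three-manifold $Y$.
\end{Prop}

\begin{proof}
After two barycentric subdivisions, we have a simplicial triangulation with $t=24^2\,t(Y)$ tetrahedra. The boundary of a neighborhood of its $1$-skeleton is a Heegaard surface. It carries an $\alpha$-curve for each triangle and a $\beta$-curve for each edge. The complementary regions of the $\alpha$-curves are four-holed spheres, one for each tetrahedron. Those of the $\beta$-curves correspond to the vertices.

Place a basepoint in each $\alpha$-region, and a different one in each $\beta$-region. Surround each basepoint of the first kind by a small new $\beta$-circle, and each of the second kind by a small new $\alpha$-circle. Now every $\alpha$-region and every $\beta$-region contains exactly one basepoint, so we have a multi-pointed Heegaard diagram of $Y$. The $\alpha$-regions, with the $\beta$-arcs they contain, belong to finitely many combinatorial types.

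On each side of each $\alpha$-curve, push a finger into the adjacent $\alpha$-region, until its tip borders the domain containing the basepoint of that region. The fingers can be taken disjoint, and each creates a bounded number of intersections. The new diagram has at most $C_2t$ intersection points, for a universal constant $C_2$.

Consider a periodic domain with nonnegative multiplicities, vanishing at all basepoints. Suppose that an $\alpha$-curve occurs in its boundary with coefficient $m$. The multiplicities just behind the two fingertips of that curve are $m$ and $-m$, so $m=0$. The domain is therefore constant on each $\beta$-region, and hence zero. Thus the diagram is admissible.

The homology of its chain complex is a direct sum of copies of $\HF(Y)$ \cite{OS3}. Each generator is a subset of the intersection points, so there are at most $2^{C_2t}$ generators.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:closed}]
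Triangulations lift to covers. So Proposition \ref{prop:upper} gives
$$\log\dim\HF(M')\ \leq\ C_0\,\frac{t(M_0)}{[M_0:M]}\,[M':M]$$
for any finite covers $M'\to M_0\to M$. This is the upper bound in (1).

If $M$ is a graph manifold with infinite fundamental group, the infimum of $t(M_0)/[M_0:M]$ over all finite covers is zero, by a theorem of Francaviglia, Frigerio and Martelli \cite{FFM}. This proves (2).
\end{proof}

\end{document}
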